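# Existence and Stability of Three-Dimensional Alfvén Discontinuities in Ideal Compressible Magnetohydrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the local existence and uniqueness of Alfvén (rotational) discontinuities for the three-dimensional ideal compressible magnetohydrodynamic equations. The data are smooth, compatible and of any size, and they satisfy a spectral condition at each point of the initial front. Planar discontinuities satisfying this condition are nonlinearly stable in the standard Sobolev spaces, with a fixed loss of derivatives. We verify the condition for every non-coplanar discontinuity in an explicit low-beta range. The proof uses coordinates carried by an Elsässer field. Its main step is an estimate for the linearized problem near zero time frequency, where a glancing magnetosonic wave meets the characteristic Alfvén wave. The nonlinear problem is then solved by the Nash–Moser theorem.

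**Keywords:** Ideal compressible magnetohydrodynamics, Alfvén discontinuity, Characteristic free boundary, Kreiss symmetrizer, Nash–Moser theorem

**Mathematics Subject Classification:** 35L50, 35L65, 35R35, 76W05

## 1 Introduction

We study piecewise smooth solutions of the ideal compressible magnetohydrodynamic (MHD) equations in $\mathbb R^3$,

$$
\begin{aligned}
&\partial_t\rho+\nabla\cdot(\rho v)=0,\\
&\partial_t(\rho v)+\nabla\cdot(\rho v\otimes v-H\otimes H)+\nabla q=0,\\
&\partial_tH-\nabla\times(v\times H)=0,\qquad \nabla\cdot H=0,\\
&\partial_t(\rho E+\tfrac12|H|^2)+\nabla\cdot\big((\rho E+p)v+H\times(v\times H)\big)=0 .
\end{aligned}\tag{1.1}
$$

The unknown $U=(\rho,v,H,S)$ consists of the density, velocity, magnetic field and entropy. Here $q=p+\frac12|H|^2$ and $E=e+\frac12|v|^2$. The pressure $p$ and internal energy $e$ are smooth functions of $(\rho,S)$ obeying the Gibbs relation. We consider states with $\rho>0$ and sound speed $c=\sqrt{p_\rho}>0$, and we set

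$$
b=H/\sqrt\rho,\qquad a=|b|,\qquad Z=v-b. \tag{1.2}
$$

Let a surface $\Gamma(t)$ separate an upstream region $(-)$ from a downstream region $(+)$. Let $n$ be its unit normal pointing downstream, and let $[\,\cdot\,]$ denote the jump. A solution that is smooth on each side is an *Alfvén discontinuity* if

$$
[\rho]=[S]=[|H|]=[H\cdot n]=0,\quad [Z]=0,\quad H\cdot n>0,\quad \Gamma(t)\text{ has normal speed }Z\cdot n. \tag{1.3}
$$

Up to the symmetry $H\mapsto-H$, these are the Rankine–Hugoniot conditions with nonzero mass flux and continuous density [12]. The plasma crosses the front at the normal Alfvén speed, and the tangential magnetic field is rotated.

System (1.1) has three kinds of characteristic discontinuities, and two of them have a nonlinear theory. Current-vortex sheets were constructed by Chen–Wang [3] and Trakhinin [19]. Contact discontinuities were constructed by Morando–Trakhinin–Trebeschi [15] in two dimensions and by Wang–Xin [22] in general. Characteristic vacuum boundaries were treated by Secchi–Trakhinin [17] and by Trakhinin–Wang, without surface tension in [20] and with it in [21]. No mass crosses any of these fronts. For noncharacteristic fronts we refer to Majda [13] and Métivier–Zumbrun [14].

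Much less is known about the third kind. Syrovatskii [18] showed that planar Alfvén discontinuities are linearly stable in an incompressible fluid. For compressible fluids, Ilin–Trakhinin [8, 9] tested the Lopatinskii condition numerically and found both neutral stability and violent instability. Whether nonplanar Alfvén discontinuities exist locally in time is recorded as an open problem by Ruan–Trakhinin [16, §4.2]. We answer this question affirmatively under the following condition.

Fix a point of the front, choose axes with $n=e_1$, and write $b^\pm=(b_1,b'^\pm)$ with $b'^\pm\neq0$. For $\operatorname{Re}\tau>0$ and $\eta\in\mathbb R^2$, put on each side $k=(k_1,i\eta)$, $\beta=b\cdot k$ and $\omega=\tau+\beta$. The dot is bilinear throughout. The magnetosonic dispersion relation

$$
P:=\omega^4-(a^2+c^2)\,\omega^2\,k\cdot k+c^2\beta^2\,k\cdot k=0 \tag{1.4}
$$

has exactly one root with $\operatorname{Re}k_1>0$. For this root define

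$$
\hat r=\frac{k\cdot k}{\omega^2},\qquad \hat z=-\frac{k+\frac12\tau\hat r\,b}{\tau+2\beta}, \tag{1.5}
$$

$$
\Delta(\tau,\eta)=b_1\Big(\hat z^+\cdot\hat z^-+\frac{\hat r^++\hat r^--a^2\hat r^+\hat r^-}{4}\Big)+\frac{\hat z_1^++\hat z_1^-}{2}. \tag{1.6}
$$

If $c\ne a$, then $\Delta$ extends continuously to $\{\operatorname{Re}\tau\ge0\}\setminus\{(0,0)\}$; see Lemma 2.3.

**Definition 1.1.** The jump is *stable* if $b'^+$ and $b'^-$ are linearly independent, $c\neq a$, and $\Delta(\tau,\eta)\neq0$ whenever $\operatorname{Re}\tau\ge0$ and $(\tau,\eta)\neq0$.

The equations determine the time derivatives of $U^\pm$ at $t=0$. We call initial data with $\nabla\cdot H_0=0$ *compatible up to order* $m$ if they satisfy (1.3) and, for $j\le m$, the quantity $(\partial_t+Z\cdot\nabla)^j(\rho,S,|H|,Z)$ has no jump at $t=0$.

**Theorem 1.1.** *Let $\Gamma_0$ be a smooth, properly embedded surface separating $\mathbb R^3$, and let $U_0^\pm$ be $C^\infty$ up to $\Gamma_0$. Suppose that the data are compatible to all orders and that the jump is stable at every point of $\Gamma_0$. Then (1.1), (1.3) has a solution, $C^\infty$ up to a $C^\infty$ front, in a neighborhood of $\{t=0\}$ in $[0,\infty)\times\mathbb R^3$. Any two such solutions coincide near $\{t=0\}$. If the data agree with a planar discontinuity outside a compact set, the solution exists on a strip $[0,T]\times\mathbb R^3$.*

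For a front $x_1=\varphi(t,x')$, write $U_\varphi^\pm=U^\pm(t,x_1+\varphi,x')$.

**Theorem 1.2.** *Let $\bar U^\pm$ be a stable planar discontinuity with front $x_1=0$ and $\bar Z=0$. There are integers $m_*>m_{**}$ with the following property. For all $T,L>0$ and $m\ge m_*$ there exist $\delta,C>0$ such that, if the data are compatible up to order $m-1$, agree with the planar ones for $|x|\ge L$, and*

$$
d_0:=\|\varphi_0\|_{H^m(\mathbb R^2)}+\sum_\pm\|U^\pm_{0,\varphi_0}-\bar U^\pm\|_{H^m(\mathbb R^3_\pm)}\le\delta,
$$

*then (1.1), (1.3) has a solution on $[0,T]$ with*

$$
\|\varphi\|_{H^{m-m_{**}}([0,T]\times\mathbb R^2)}+\sum_\pm\|U^\pm_\varphi-\bar U^\pm\|_{H^{m-m_{**}}([0,T]\times\mathbb R^3_\pm)}\le Cd_0 .
$$

For example, every perturbation supported away from the front and preserving $\nabla\cdot H=0$ is compatible. Theorem 1.2 then follows it through its interaction with the front. The next result gives an explicit range of stable jumps.

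**Theorem 1.3.** *Every jump with linearly independent $b'^+,b'^-$ and*

$$
6ac\le b_1^2 \tag{1.7}
$$

*is stable.*

Thus, for any oblique field and any rotation angle other than $0$ and $180^\circ$, the two theorems apply when the plasma beta is below an explicit threshold.

A zero of $\Delta$ with $\operatorname{Re}\tau>0$ produces growing modes at arbitrarily high frequency, so that part of Definition 1.1 cannot be dropped. We do not treat the coplanar case, the case $c=a$, or the case in which $\Delta$ has zeros only on $\operatorname{Re}\tau=0$. We do not claim that (1.7) or the loss $m_{**}$ is optimal.

We now reduce the problem to a fixed domain. Put $D=\partial_t+Z\cdot\nabla$ and $B=b\cdot\nabla$, so that $D+B$ is the material derivative. From $\nabla\cdot H=0$ we have $\nabla\cdot b=-\frac12B\log\rho$. The induction and momentum equations give

$$
(D+B)b=Bv+\tfrac12b\,(D+B)\log\rho,\qquad (D+B)v+\rho^{-1}\nabla q=Bb+\tfrac12b\,B\log\rho .
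$$

Subtract these. Given the third line of (1.1), the remaining equations are equivalent to

$$
\begin{aligned}
&(D+2B)Z+\rho^{-1}\nabla q+\tfrac12b\,D\log\rho=0,\\
&(D+\tfrac12B)\log\rho+\nabla\cdot Z=0,\qquad (D+B)S=0 .
\end{aligned}\tag{1.8}
$$

Suppose that the initial front is $x_1=\varphi_0(x')$. On each side define $X_0$ by $\partial_1X_0=b_0\circ X_0$ and $X_0(0,y')=(\varphi_0(y'),y')$. Let $X(t,y)$ be the flow of $Z$ starting from $X_0$. Since $v\times H=Z\times H$, the magnetic field is frozen into this flow. With $M=\nabla_yX$ and $J=\det M$ we therefore have

$$
Z=\partial_tX,\quad H=\frac{\varpi(y')}{J}\,\partial_1X,\quad D=\partial_t,\quad\nabla=M^{-\mathsf T}\nabla_y,\quad B=b_\nu\partial_1 . \tag{1.9}
$$

Here $\nu=M^{-\mathsf T}e_1$ and $b_\nu=b\cdot\nu>0$. The flux density $\varpi=H_0\cdot(1,-\nabla'\varphi_0)|_{\Gamma_0}$ is the same on both sides.

Conversely, any field $H$ given by (1.9) satisfies the third line of (1.1). If $[X]=0$, it also satisfies $[H\cdot n]=0$. Let $u=(X,\log\rho,S)$, and let $\mathbb L(u)$ be the left side of (1.8) with the substitutions (1.9). The problem becomes

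$$
\mathbb L(u)=0\quad\text{for }\pm y_1>0,\qquad \mathbb B(u):=\big([X],[\log\rho],[S],[q]\big)=0\quad\text{for }y_1=0. \tag{1.10}
$$

Our general scheme is that of [4, 19, 21]: Alinhac's good unknown [1], a regularization of the linearized problem, tame estimates, and Nash–Moser inversion. Wang–Xin [22] combined Lagrangian coordinates with the frozen-in formula for contact discontinuities. Here the fluid velocity is replaced by the Elsässer variable $Z$ [5]. The basic linear estimate, however, requires a new argument.

System (1.8) contains no derivative of the direction of $H$. Together with the equation for $|H|$, it is a noncharacteristic system for six quantities that are continuous across the front. Its Lopatinskii determinant is $\Delta$, and Kreiss's method [11] applies to it. This does not close the estimate, because the direction of $H$ occurs in the coefficients and is recovered with a loss of one derivative at low time frequencies. The usual MHD energy does control that direction. But its boundary flux pairs the total pressure with the normal magnetic field, and bounding it requires half a derivative more than Kreiss's estimate provides.

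We overcome this in two ways. Upstream, we propagate a stronger norm, which gives the missing regularity for the waves convected into the front. This is not enough when $\tau=0$ and $\eta$ is parallel to $b'^+$ or $b'^-$, since a magnetosonic wave is then glancing. Such frequencies occur for every oblique discontinuity in three dimensions. Near them we apply a scalar integral operator in the normal variable. It is close to the identity and commutes with the equations up to lower-order terms, and it removes the irregular part of the pressure trace.

Section 2 treats the linearized problem. Theorems 1.1 and 1.2 are proved in Section 3, and Theorem 1.3 in Section 4.

## 2 Well-Posedness of the Linearized Problem

### 2.1 Main Theorem for the Linearized Problem

Fix a stable planar discontinuity with $\bar Z=0$. In the variables (1.9) it is a solution $\bar u$ with $\bar X^\pm=y_1\bar b^\pm+(0,y')$ and $\bar\varpi=\bar H_1$. Let $\varOmega^\pm=\{t<1,\ \pm y_1>0\}$ and $\varSigma=\{t<1,\ y_1=0\}$. Norms are summed over the two sides. We linearize about an arbitrary nearby state $(u,\varpi)$, which need not solve any equation:

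$$
\mathbb L'(u)\,\delta u=f\ \text{ in }\varOmega^\pm,\qquad \mathbb B'(u)\,\delta u=g\ \text{ on }\varSigma,\qquad \delta u=0\ \text{ for }t<0. \tag{2.1}
$$

**Theorem 2.1.** *There exist $N\in\mathbb N$, $\delta_0>0$ and $\kappa\in(0,\frac12]$ with the following property. Let $(u-\bar u,\varpi-\bar\varpi)\in H^\infty$ have $H^N$ norm at most $\delta_0$, and let $f,g\in H^\infty$ vanish for $t<0$. Then (2.1) has a unique solution in $H^\infty$, and for $m\ge3$*

$$
\|\delta u\|_{H^m}\le C_m\Big(\|(f,g)\|_{H^{m+2}}+\|(u-\bar u,\varpi-\bar\varpi)\|_{H^{m+N}}\|(f,g)\|_{H^2}\Big). \tag{2.2}
$$

*If $f$ and $g$ vanish in $\{t+\kappa\langle y\rangle<t_0\}$ with $t_0\le1$, then so does $\delta u$.*

Let $\xi=\delta X$. For a quantity $\phi$ computed from $u$, the good unknown is $\dot\phi=\delta\phi-\xi\cdot\nabla\phi$. Set

$$
z=\dot Z,\quad \pi=\dot q/\rho,\quad r=(\log\rho)^{\boldsymbol\cdot},\quad s=\dot S,\quad h=\dot H/\sqrt\rho,\qquad Y=(z,\pi,r,s).
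$$

We also use the components $\boldsymbol\xi=\varpi M^{-1}\xi$, $\mathbf z=\varpi M^{-1}z$ and $\mathbf h=J\sqrt\rho\,M^{-1}h$, and we put $W=(Y,\mathbf h)$. From $z=\partial_t\xi-\xi\cdot\nabla Z$, $\dot H=\nabla\times(\xi\times H)$ and the Piola identity,

$$
\mathbf z=\partial_0\boldsymbol\xi,\qquad \mathbf h=\operatorname{curl}_y(\boldsymbol\xi\times e_1), \tag{2.3}
$$

where for the moment $\partial_0=\partial_t$.

The dot commutes with Eulerian derivatives. Hence $\mathbb L'(u)\delta u$ is the Eulerian linearization of (1.8), applied to the dotted quantities, plus $\xi\cdot\nabla\mathbb L(u)$. With $d=p_S/\rho$ we arrive at the system

$$(\partial_0+2B)z+\nabla\pi+\tfrac12b\,\partial_0r=F_1,\tag{2.4a}$$

$$(\partial_0+\tfrac12B)r+\nabla\cdot z=F_2,\tag{2.4b}$$

$$(\partial_0+B)s=F_3,\tag{2.4c}$$

$$\partial_0\mathbf h-\operatorname{curl}_y(\mathbf z\times e_1)=F_4,\tag{2.4d}$$

$$\operatorname{div}_y\mathbf h=F_5,\tag{2.4e}$$

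$$\pi-c^2r-ds-b\cdot h=F_6,\tag{2.4f}$$

$$Y^+-\Theta Y^-=F_\varSigma\quad\text{on }y_1=0.\tag{2.4g}$$

The matrix $\Theta$ multiplies $\pi$ by $\rho^-/\rho^+$ and fixes the other components. Problem (2.1) is equivalent to (2.3)–(2.4), for functions vanishing in the past, with

$$
(F_1,F_2,F_3)=f+\mathcal C(W,\boldsymbol\xi),\qquad F_4=F_5=F_6=0,\qquad F_\varSigma=\tilde g+\mathcal C(\boldsymbol\xi^+,\boldsymbol\xi^-). \tag{2.5}
$$

The letter $\mathcal C$ denotes multiplication by smooth matrix functions of $u$, $\varpi$ and their derivatives. These matrices vanish at the planar state. We obtain $\tilde g$ from $g$ by differentiating the first entry in $t$, dividing the last by $\rho^+$, and reordering.

**Notation.**

(i) In the rest of this section the basic state and the data are extended to all $t\in\mathbb R$, the data with compact support in $t$. Unknowns and data are multiplied by $e^{-\gamma t}$, with $\gamma$ large. We write $\|\cdot\|$ for the $L^2$ norm on $\{\pm y_1>0\}$ and $|\cdot|$ for the $L^2$ norm on $\{y_1=0\}$.

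(ii) Let $\theta=(\theta_0,\theta_2,\theta_3)$ be dual to $(t,y')$, and let $0\le\varepsilon\le1/\gamma$. From now on $\partial_0,\partial_2,\partial_3$ are the Fourier multipliers with symbols
$$\tau=\gamma+i\theta_0\langle\varepsilon\theta\rangle^{-1},\qquad i\eta_j=i\theta_j\langle\varepsilon\theta\rangle^{-1}\quad(j=2,3).$$
They are used also in $\nabla$, $\operatorname{curl}_y$ and $\operatorname{div}_y$. The case $\varepsilon=0$ is the original problem. We put $\Lambda=|(\tau,\eta)|$ and $|g|_s=|\Lambda^sg|$.

(iii) A smooth function of the coefficients and of $(\tau,\eta)$, homogeneous of degree $j$, is a symbol of weight $\Lambda^j$ for the metric $|d(t,y')|^2+\Lambda^{-2}|d\theta|^2$. This holds uniformly in $\gamma$ and $\varepsilon$, because $\varepsilon\le\sqrt2/\Lambda$. We use the corresponding calculus [7, §§18.4–18.6], with $y_1$ as a parameter, and write $O_j$ for an operator of order $j$. Thus $O_0$ is bounded on $L^2$, products and adjoints are given by the symbols up to one order lower, Gårding's inequality holds, and $[\partial_i,O_j]=O_j$ for $i=0,1,2,3$. For large $\gamma$, the norm of an operator of order zero is at most twice any positive bound for its symbol.

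(iv) The constants in $\lesssim$ are independent of $\gamma$ and $\varepsilon$. They involve finitely many derivatives of the basic state, and $N$ is chosen accordingly.

### 2.2 Frozen Coefficients

Up to sources and zero-order terms, (2.4d) reads

$$
\partial_0h-Bz+b\,\nabla\cdot z=0. \tag{2.6}
$$

Applying $\partial_0$ to (2.4f) then gives, in the same sense,

$$
\partial_0(\pi-c^2r-ds)-b\cdot Bz+a^2\nabla\cdot z=0. \tag{2.7}
$$

Equations (2.4a–c) and (2.7) form a system for $Y$ alone. Freeze its coefficients and drop the right sides. On functions $e^{\tau t+\lambda y_1+i\eta\cdot y'}$ the gradient acts as

$$
k=\lambda\nu+ik_0,\qquad k_0=M^{-\mathsf T}(0,\eta),\qquad b\cdot k_0=0,\qquad \beta=b\cdot k=b_\nu\lambda .
$$

For the planar state this agrees with the notation of (1.4), and $\operatorname{Re}\lambda=b_1\operatorname{Re}k_1$. Up to sign, the determinant of the system is

$$
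(\tau+\beta)(\tau+2\beta)P. \tag{2.8}
$$

The three factors describe entropy, Alfvén and magnetosonic waves. If $P=0$ and the other factors are nonzero, substitution shows that $\hat Y=(\hat z,1,\hat r,0)$, given by (1.5), is a null vector.

The coefficient of $\lambda^6$ in (2.8) is $2b_\nu^4(b_\nu^2-a^2|\nu|^2)\neq0$. So the system can be written as $\partial_1Y=GY$, with $G$ linear in $(\tau,\eta)$.

The subspace $\{s=0\}$ is invariant under $G$. On it, multiply (2.4a), (2.4b) and (2.7) by $z+\frac12rb$, $\pi-a^2r$ and $r$, respectively, and add. This gives a conservation law whose density and normal flux are

$$
\begin{aligned}
\mathcal Q&=\tfrac12|z+\tfrac12rb|^2+\operatorname{Re}(\pi\bar r)-\tfrac12(a^2+c^2)|r|^2,\\
\mathcal F&=b_\nu\big(|z|^2+\tfrac12\operatorname{Re}(\pi\bar r)-\tfrac14a^2|r|^2\big)+\operatorname{Re}(\bar\pi\,\nu\cdot z).
\end{aligned}\tag{2.9}
$$

In terms of the real symmetric matrices of these forms,

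$$
\mathcal FG=-\tau\mathcal Q-iA(\eta)\quad\text{on }\{s=0\},\qquad A(\eta)\text{ real symmetric}. \tag{2.10}
$$

Completing squares shows that $\mathcal F$ is nondegenerate, since $a|\nu|>b_\nu$.

We regard $\pi$ and $\ell_g:=ik_0\cdot z/\Lambda$ as linear forms in $Y$.

**Lemma 2.2.** *Let $|\eta_0|=1$, and consider either side.*

*(a) For coefficients near the planar ones and $(\tau,\eta)$ near $(0,\eta_0)$, the matrix $G$ has four eigenvalues $\tau\mu_1,\dots,\tau\mu_4$ with smooth eigenprojections of rank one. The $\mu_j$ are smooth, and $\operatorname{Re}(\tau\mu_j)/\gamma$ is smooth and negative.*

*(b) For the planar state at $(0,\eta_0)$, the other two eigenvalues are nonzero. If $\eta_0$ is not parallel to $b'$, their real parts have opposite signs, and we call the side elliptic. Otherwise they both equal some $\lambda_0\in i\mathbb R$, and*

$$
\pi G=\lambda_0\pi+c_0\ell_g,\qquad \ell_gG=\lambda_0\ell_g,\qquad c_0\ne0 .
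$$

*In that case we call the side glancing.*

*Proof.* At $\tau=0$, (2.8) equals $2\beta^4(\beta^2-a^2k\cdot k)$, so zero is an eigenvalue of algebraic multiplicity four. The equations show that $\ker G=\{\pi=\ell_g=0\}$, which has dimension four. This is true for all nearby coefficients and $\eta$. The corresponding spectral block is holomorphic in $\tau$ and vanishes at $\tau=0$, so it is $\tau$ times a smooth matrix.

Put $\beta=\tau m$ in (2.8), divide by $\tau^4$, and let $\tau\to0$. We obtain

$$
(1+m)(1+2m)\big((a^2+c^2)(1+m)^2-c^2m^2\big)=0 .
$$

The roots are $-1$, $-\frac12$ and $-\big(1\pm c/\sqrt{a^2+c^2}\big)^{-1}$. They are distinct and negative. This gives smooth $\mu_j$ and smooth projections. For imaginary $\tau$ the divided polynomial has real coefficients in $m$, so $\mu_j$ is real. Hence $\operatorname{Im}\mu_j$ is divisible by $\gamma$, and (a) follows for small $|\tau|$.

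The other two eigenvalues solve $\beta^2=a^2k\cdot k$. This equation is invariant under $\lambda\mapsto-\bar\lambda$. By the Cauchy–Schwarz inequality, it has an imaginary root exactly when $k$ is parallel to $b$. This happens exactly when $\eta_0\parallel b'$, and the root is then double.

The span of $\pi$ and $\ell_g$ is the annihilator of $\ker G$, so $G$ acts on it with these two eigenvalues. Eliminating $\partial_1z$ between (2.4a) and (2.7) at $\tau=0$ gives

$$
(a^2|\nu|^2-b_\nu^2)\,\partial_1\pi=a^2\big(2b_\nu\,ik_0\cdot z-i(\nu\cdot k_0)\pi\big).
$$

Thus $c_0\neq0$. At the double root the eigenvector has $z=-k\pi/(2\beta)$ parallel to $b$, so $\ell_g$ vanishes on it. This proves (b). ∎

**Lemma 2.3.** *For $\gamma>0$, the matrix $G$ has one eigenvalue in $\operatorname{Re}\lambda>0$ and five in $\operatorname{Re}\lambda<0$. For the planar state, let $\mathbb E^+$ be the stable subspace of $G^+$ and $\mathbb E^-$ the unstable subspace of $G^-$.*

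*(a) These spaces and $\Delta$ extend continuously to $\gamma=0$. Moreover $\mathbb E^+\oplus\mathbb E^-=\mathbb C^6$ if and only if $\Delta\neq0$.*

*(b) For every $K$ and every frequency with $\gamma\ge0$ and $\Lambda=1$, there are smooth Hermitian matrices $\mathbf S^\pm$, defined for nearby frequencies and coefficients, such that*

$$
\mathbf S^\pm Y\cdot\bar Y\ge K\operatorname{dist}(Y,\mathbb E^\pm)^2-|Y|^2 , \tag{2.11}
$$

*where $\mathbb E^\pm$ are taken at the given frequency. In a smooth basis $\pm\operatorname{Re}(\mathbf S^\pm G^\pm)$ is block diagonal, and each block is $\gamma$ or $\Lambda$ times a smooth positive definite matrix.*

*Proof.* For imaginary $k$, all roots $\tau$ of (2.8) are imaginary. So $G$ has no imaginary eigenvalue when $\gamma>0$, and we may count eigenvalues at $\eta=0$. For the planar state the wave speeds are then $b_1$, $2b_1$, $b_1\pm c_s$ and $b_1\pm c_f$. The slow and fast speeds satisfy $c_s<b_1<c_f$, because $b'\ne0$. Exactly one speed is negative, and it belongs to the factor $P$.

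For (b), split $G$ smoothly into blocks according to its eigenvalues at the given point. Blocks with $\operatorname{Re}\lambda\ne0$ have Lyapunov symmetrizers.

Suppose next that $\lambda$ is imaginary and that $\tau$ is a simple root of (2.8) for the corresponding $k$. We use Kreiss's lemma ([11]; see [14, Theorem 3.4 and Proposition 5.1] for the blockwise form). It states that the stable and unstable subspaces of such a block have limits at $\gamma=0$. It also states that, for every $K$, the block has a smooth symmetrizer satisfying (2.11), with $\pm\operatorname{Re}(\mathbf SG)$ equal to $\gamma$ times a smooth positive definite matrix.

It remains to consider multiple roots $\tau$. If $\beta=0$, a multiple root is $\tau=0$, and Lemma 2.2(a) splits the block into four scalar blocks of the required kind.

If $\beta\ne0$, the four roots of $P$ are distinct because $c\neq a$, and they differ from $-\beta$. At $\tau=-2\beta$ we have $P=\beta^2(\beta^2-a^2k\cdot k)$. So the only remaining case is $k\parallel b$ with $\tau=-2\beta$, where the root is double. The eigenspace is then the plane $\{b\cdot z=0,\ \pi=r=s=0\}$, on which $\mathcal Q$ and $\mathcal F$ are positive definite.

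There is no Jordan chain in this case. Indeed, the block lies in $\{s=0\}$, and $\mathcal F(G-\lambda)$ is skew-Hermitian by (2.10). An eigenvector in the range of $G-\lambda$ would therefore be a null vector of $\mathcal F$. So the block has size two. Since $\operatorname{Re}(\mathcal FG)=-\gamma\mathcal Q$, it is stable for $\gamma>0$, and suitable multiples of $\mathcal F$ are the required symmetrizers. This proves (b).

For (a), the unstable root extends continuously to $\gamma=0$, since its set of limit points is finite and connected. It does not belong to the multiple-root blocks just discussed, because those are stable. Hence $(\tau+\beta)(\tau+2\beta)\neq0$ at this root, and $\hat Y^\pm$ are continuous up to $\gamma=0$.

We have $\mathbb E^-=\mathbb C\hat Y^-$, while $\mathbb E^+$ is the kernel of the left eigenvector of $G^+$ for its unstable root. By (2.10), that left eigenvector equals $(\mathcal F\hat Y^+)^{\mathsf T}\neq0$ on $\{s=0\}$. Its last component is determined continuously, since $\tau+\beta\ne0$. Finally, $\mathcal F$ is the same on both sides and $\mathcal F\hat Y^+\cdot\hat Y^-=\Delta/b_1$. ∎

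Near $(0,\eta_0)$ we shall use six linear forms, homogeneous of degree zero.

- The forms $\ell_1,\dots,\ell_4$ are left eigenvectors of $G^-$ for the eigenvalues $\tau\mu_j$.
- If the side $\pm$ is elliptic, $\ell^\pm$ is a left eigenvector of $G^\pm$ for the eigenvalue in Lemma 2.2(b) with $\pm\operatorname{Re}\lambda>0$.
- If the side $\pm$ is glancing, $\ell^\pm=\ell_g$.

At the base point the common kernel of $\ell_1,\dots,\ell_4,\ell^-$ is $\mathbb E^-$, and $\ker\ell^+=\mathbb E^+$. Since $\Delta\neq0$, **the six forms are independent**. Since $b'^+$ and $b'^-$ are independent, **at most one side is glancing**.

### 2.3 The Basic *a priori* Estimate

On the downstream side put $\|\phi\|_\sharp=\|\phi\|$. On the upstream side and on the boundary put

$$
\begin{aligned}
\|\phi\|_\sharp&=\inf\big\{\|\Lambda\phi_0\|+\|\Lambda\phi_1\|+\|\partial_1\phi_1\|:\ \phi=\partial_0\phi_0+\partial_1\phi_1\big\},\\
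|g|_\sharp&=\inf\big\{|\Lambda g_0|+\gamma^{-1/2}|g_1|_{1/2}:\ g=\partial_0g_0+g_1\big\}.
\end{aligned}
$$

Since $\gamma\le|\tau|\le\Lambda$, the definitions give

$$
\|\phi\|\le\|\phi\|_\sharp\le\gamma^{-1}\|\Lambda\phi\|,\qquad\|\partial_0\phi\|_\sharp\le\|\Lambda\phi\|,\qquad\|\partial_0^{-1}\phi\|_\sharp\le\gamma^{-1}\|\phi\|_\sharp, \tag{2.12}
$$

$$
\|\phi\|_\sharp\lesssim\|\phi\|+\|\Lambda\phi_1\|+\|\phi_2\|_\sharp\qquad\text{if }\phi=\partial_1\phi_1+\phi_2, \tag{2.13}
$$

$$
|g|+\gamma^{1/2}|\partial_0^{-1}g|_{1/2}\lesssim|g|_\sharp\le\gamma^{-1/2}|g|_{1/2}. \tag{2.14}
$$

Every $O_0$ is bounded in both $\sharp$ norms. To see this, commute it with $\partial_0$ and $\partial_1$ in the defining decomposition, and bound the commutators by the upper estimates in (2.12) and (2.14). We also use the trace inequality $|\phi|_s^2\le2\|\Lambda^{s+1/2}\phi\|\,\|\Lambda^{s-1/2}\partial_1\phi\|$.

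**Proposition 2.4.** *If $\delta_0$ is small and $\gamma$ is large, every $W\in H^2$ satisfying (2.4) obeys*

$$
\gamma\big(\|W\|_\sharp+|\partial_0^{-1}Y|_{1/2}\big)+\gamma^{1/2}|Y|\lesssim\mathcal N:=\sum_{j=1}^5\|F_j\|_\sharp+\|\Lambda F_6\|+|F_\varSigma|_{1/2}. \tag{2.15}
$$

The sources here are arbitrary, so by density we may assume $W\in H^\infty$. Set

$$
\mathcal R=\gamma^{-1/2}(\mathcal N+\|W\|_\sharp).
$$

It suffices to bound the left side of (2.15) by $C\gamma^{1/2}\mathcal R$, since $\|W\|_\sharp$ can then be absorbed.

Call $\phi$ a *remainder* if $\|\phi\|_\sharp\lesssim\gamma^{1/2}\mathcal R$, and write $\simeq$ for equality up to a remainder. Call a boundary function $g$ *regular* if $|g|_\sharp\lesssim\mathcal R$. The functions $O_0W$ and $\partial_0F_6$ are remainders, so

$$
\partial_1Y\simeq\operatorname{Op}(G)Y,\qquad\partial_0h\simeq Bz-b\,\nabla\cdot z,\qquad\nabla\cdot h\simeq0. \tag{2.16}
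$$

We use finite partitions of unity by Fourier multipliers $\chi(\tau,\eta)$, homogeneous of degree zero and with small supports. They are chosen first, then $\delta_0$, and then $\gamma$. Symbols defined near $\operatorname{supp}\chi$ are extended to all frequencies with the same sign conditions.

By the first relation in (2.16), $\chi W$ solves (2.4a–f) with sources that are again bounded by $C\gamma^{1/2}\mathcal R$ in the norms of (2.15). We arrange that each $\chi$ either vanishes in a conic neighborhood of $\tau=0$, or is supported near one ray through a point $(0,\eta_0)$. We say that $\chi$ is of the *first* or *second kind*, respectively.

**2.3.1. Estimate of $Y$.** By Lemma 2.3(a), for large $K$ the inequality (2.11) implies

$$
\sum_\pm\mathbf S^\pm Y^\pm\cdot\overline{Y^\pm}\ge\sum_\pm|Y^\pm|^2-C|Y^+-\Theta Y^-|^2 .
$$

Pair the equation for $\chi Y^\pm$ with $\operatorname{Op}(\mathbf S^\pm)\chi Y^\pm$, integrate in $y_1$, and apply Gårding's inequality. Summing over the partition gives Kreiss's estimate

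$$
\gamma^{1/2}\|Y\|+|Y|\lesssim\mathcal R. \tag{2.17}
$$

In particular $O_{-1}Y$ and $\chi Y^+-\Theta\chi Y^-$ are regular on the boundary.

**2.3.2. The convected waves upstream.** Let $\chi$ be of the second kind, and set $w_j=\operatorname{Op}(\ell_j)\chi Y^-$ for $j\le4$. Then $\partial_1w_j\simeq\partial_0\operatorname{Op}(\mu_j)w_j$. By the definition of the upstream norm,

$$
\partial_1w_j=\partial_0\operatorname{Op}(\mu_j)w_j+\partial_0\phi_0+\partial_1\phi_1,\qquad\|\Lambda\phi_0\|+\|\Lambda\phi_1\|+\|\partial_1\phi_1\|\lesssim\gamma^{1/2}\mathcal R .
$$

The function $w=\partial_0^{-1}(w_j-\phi_1)$ therefore solves

$$
\partial_1w=\operatorname{Op}(\mu_j)\partial_0w+\operatorname{Op}(\mu_j)\phi_1+\phi_0\qquad(y_1<0).
$$

Since $\operatorname{Re}(\tau\mu_j)/\gamma$ is a negative symbol, the energy estimate for $\Lambda w$ gives $\gamma^{1/2}\|\Lambda w\|+|\Lambda w|\lesssim\mathcal R$. This is justified by tangential mollification. Also $|\phi_1|_{1/2}\lesssim\gamma^{1/2}\mathcal R$ by the trace inequality. From $w_j=\partial_0w+\phi_1$ we conclude that

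$$
\gamma^{1/2}\|w_j\|_\sharp+|w_j|_\sharp\lesssim\mathcal R\qquad(j=1,\dots,4). \tag{2.18}
$$

**2.3.3. Recovery of the upstream norm.** We claim that

$$
\|W\|_\sharp\lesssim\|W\|+\gamma^{-1/2}\mathcal R. \tag{2.19}
$$

Only the upstream side is in question. Call a function *controlled* if its $\sharp$ norm is bounded by a constant times the right side of (2.19). If $\chi$ is of the first kind, then $\chi W=\partial_0(\partial_0^{-1}\chi W)$ is controlled. So let $\chi$ be of the second kind.

The functions $w_j$ are controlled by (2.18). By (2.16) and (2.13), so is $\Lambda^{-1}\operatorname{Op}(G)\chi Y$. At $\tau=0$ the forms $\ell_1,\dots,\ell_4$ are independent on $\ker G$. Hence the symbol $(\ell_1,\dots,\ell_4,G/\Lambda)$ has a smooth left inverse, and $\chi Y$ is controlled.

By (2.4f), $b\cdot\chi h$ is controlled. By $\nabla\cdot h\simeq0$ and (2.13), so is $\Lambda^{-1}\operatorname{Op}(ik_0)\cdot\chi h$.

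For the third component of $h$, put $\Xi=b\times\chi(z+2h)$. Adding (2.4a) to twice the second relation in (2.16), and taking the cross product with $b$, gives

$$
\partial_0\Xi+b\times\nabla\chi\pi\simeq0 .
$$

The second-order part of $\nabla\cdot(b\times\nabla\,\cdot\,)$ vanishes by antisymmetry. Taking the divergence, we obtain

$$
\partial_0\nabla\cdot\Xi=\phi_0+\sum_{j=1}^3\partial_j\phi_j
$$

with remainders $\phi_0,\dots,\phi_3$. Consequently

$$
\Lambda^{-1}\operatorname{Op}(ik_0)\cdot\Xi=\partial_1\Lambda^{-1}\big(\partial_0^{-1}\phi_1-\nu\cdot\Xi\big)+\partial_0^{-1}O_0(\phi_0,\phi_2,\phi_3)+O_{-1}\Xi .
$$

This is controlled by (2.12) and (2.13). The forms $b\cdot h$, $k_0\cdot h$ and $k_0\cdot(b\times h)$ are independent, because $b\perp k_0$. So $\chi h$ is controlled, and (2.19) follows.

In view of (2.17) and (2.19), it remains to prove for each $\chi$ that

$$
\|\chi W\|+|\partial_0^{-1}\chi Y|_{1/2}\lesssim\gamma^{-1/2}\mathcal R. \tag{2.20}
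$$

For $\chi$ of the first kind this follows from (2.17). Indeed $\partial_0h\simeq O_1Y$ by (2.16), and $|\tau|\gtrsim\Lambda$ on the support of $\chi$. From now on $\chi$ is of the second kind.

**2.3.4. An elliptic side.** On an elliptic side we have

$$
\big|\operatorname{Op}(\ell^\pm)\chi Y^\pm\big|_\sharp\lesssim\mathcal R,\qquad\|\chi W\|\lesssim|\partial_0^{-1}\chi Y|_{1/2}+\gamma^{-1/2}\mathcal R. \tag{2.21}
$$

To see this, let $\ell$ be a left eigenvector for one of the two elliptic eigenvalues $\lambda$, and put $w=\operatorname{Op}(\ell)\chi Y$. Then $\partial_1w\simeq\operatorname{Op}(\lambda)w$ and $|\operatorname{Re}\lambda|\gtrsim\Lambda$. Pair this equation with $\Lambda w$. If $\ell=\ell^\pm$, the boundary term has the good sign and $|w|_{1/2}\lesssim\gamma^{1/2}\mathcal R$. By (2.14) this is the first assertion.

For either eigenvalue, apply $\partial_0^{-1}$ to the equation before pairing. The commutator $\partial_0^{-1}O_1\partial_0^{-1}w$ is absorbed for large $\gamma$, and we get

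$$
\|\Lambda\partial_0^{-1}w\|\lesssim|\partial_0^{-1}\chi Y|_{1/2}+\gamma^{-1/2}\mathcal R .
$$

Let $w',w''$ be the two elliptic components. By (2.4b), (2.16) and Lemma 2.2(a),

$$
\partial_0\chi(h-br)\simeq b_\nu\partial_1\chi(z+\tfrac12rb)\simeq\partial_0O_0Y+O_1w'+O_1w''.
$$

Applying $\partial_0^{-1}$ and using (2.17) proves the second assertion.

If both sides are elliptic, all six independent forms give regular traces, by (2.18), (2.21) and (2.4g). So $\chi Y^\pm$ are regular, and (2.20) follows from (2.14) and (2.21).

**2.3.5. The MHD energy.** For a glancing side we need the following one-sided estimate.

**Lemma 2.5.** *Let $\widetilde W=(\widetilde Y,\widetilde{\mathbf h})$ solve (2.4a–f) on one side. Suppose that*

$$
\sum_{j\le5}\|\widetilde F_j\|+\|\Lambda\widetilde F_6\|+\|\widetilde W\|\lesssim\gamma^{1/2}\mathcal R,\qquad|\widetilde Y|\lesssim\mathcal R .
$$

*Then*

$$
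\gamma^{1/2}\|\widetilde W\|\lesssim\mathcal R+|\widetilde\pi|_\sharp,\qquad\big|\partial_0^{-1}\operatorname{Op}(\ell_g)\widetilde Y\big|_{1/2}\lesssim\|\widetilde W\|+\gamma^{-1/2}\mathcal R. \tag{2.22}
$$

*Proof.* We drop the tildes. In this proof $\simeq$ denotes equality up to $O(\gamma^{1/2}\mathcal R)$ in $L^2$. Superscripts denote components.

Equations (2.4d,e) have constant coefficients and imply $\operatorname{div}_yF_4=\partial_0F_5$. This identity, (2.4e) and the trace inequality give

$$
|\mathbf h^1|_{-1/2}\lesssim\|W\|+\gamma^{-1/2}\mathcal R,\qquad|F_4^1|_{-1/2}\lesssim\gamma^{1/2}\mathcal R .
$$

The first component of (2.4d) is

$$
\partial_0\mathbf h^1=-\partial_2\mathbf z^2-\partial_3\mathbf z^3+F_4^1=-\Lambda\big(\varpi\operatorname{Op}(\ell_g)+O_{-1}\big)Y+F_4^1 .
$$

This proves the second estimate in (2.22). It also shows that $|\partial_0\mathbf h^1|_{-1}\lesssim\mathcal R$. By the definition of $|\cdot|_\sharp$, for any boundary function $g$,

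$$
|\langle g,\mathbf h^1\rangle|\le|g|_\sharp\big(|\partial_0\mathbf h^1|_{-1}+\gamma^{1/2}|\mathbf h^1|_{-1/2}\big)\lesssim|g|_\sharp\big(\mathcal R+\gamma^{1/2}\|W\|\big). \tag{2.23}
$$

Now set $\dot v=z+h-\frac12rb$, $\dot p=c^2r+ds$ and $\mathcal D=\partial_0+B$. Linear combinations of (2.4a–e) give

$$
\begin{aligned}
&\mathcal D\dot v+\nabla\pi-Bh\simeq0,&&\mathcal Dh-B\dot v+b\,\nabla\cdot\dot v\simeq0,\\
&c^{-2}\mathcal D\dot p+\nabla\cdot\dot v\simeq0,&&\mathcal Ds\simeq0 .
\end{aligned}
$$

Pair these with $\dot v,h,\dot p,s$, add, and use $\dot p+b\cdot h=\pi-F_6$. The boundary flux is

$$
\tfrac12b_\nu\big(|\dot v-h|^2+c^{-2}|\dot p|^2+|s|^2\big)+\operatorname{Re}(\bar\pi\,\nu\cdot\dot v).
$$

It is a quadratic form in $Y$ plus $\operatorname{Re}(\bar\pi\,\mathbf h^1)/(J\sqrt\rho)$, and the last term is bounded by (2.23).

The only other term that needs comment is $\langle F_6,\nabla\cdot\dot v\rangle$. Since $\nabla\cdot\dot v\simeq-\mathcal Dr\simeq O_1Y$, it is $O(\gamma^{1/2}\mathcal R\|W\|+\mathcal R^2)$. Finally, $(\dot v,h,\dot p,s)$ and $F_6$ determine $W$ algebraically. Hence

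$$
\gamma\|W\|^2\lesssim\big(\mathcal R+|\pi|_\sharp\big)\big(\mathcal R+\gamma^{1/2}\|W\|\big),
$$

which proves the first estimate. ∎

**2.3.6. A glancing side.** Suppose that the side $\pm$ is glancing, so that the other side is elliptic. Use (2.4g) to express all six forms in terms of the trace on the glancing side. Five of them give regular traces, by (2.18) and (2.21). The sixth is $\ell_g$. Let $Y_\circ$ be a smooth nonzero vector, homogeneous of degree zero, annihilated by the five regular forms. Then $\ell_gY_\circ\neq0$.

For small $\delta>0$ put $\lambda_*=\lambda_0\pm\delta$. At the base point, Lemma 2.2(b) gives

$$
\pi(G-\lambda_*)^{-1}Y_\circ=\frac{\pi Y_\circ}{\lambda_0-\lambda_*}-\frac{c_0\,\ell_gY_\circ}{(\lambda_0-\lambda_*)^2}.
$$

This has modulus at least $C^{-1}\delta^{-2}$. Near the base point we may therefore define a scalar symbol of order zero by

$$
\sigma=-\frac{\pi Y_\circ}{\Lambda\,\pi(G-\lambda_*\Lambda)^{-1}Y_\circ},\qquad|\sigma|\le C\delta^2,
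$$

with $C$ independent of $\delta$. We evaluate $\sigma$ on the boundary and extend it independently of $y_1$. By construction, the form

$$
\pi\big(I+\sigma\Lambda(G-\lambda_*\Lambda)^{-1}\big) \tag{2.24}
$$

vanishes on $Y_\circ$. It is therefore a smooth combination of the five regular forms.

Since $\pm\operatorname{Re}\lambda_*=\delta$, the operator $\partial_1-\lambda_*\Lambda$ is invertible on the half-line $\pm y_1>0$ with no boundary condition. Its inverse $R$ is given by integration from $\pm\infty$. It commutes with $\partial_1$ and satisfies

$$
\|\Lambda R\phi\|\le\delta^{-1}\|\phi\|,\qquad\|R\partial_1\phi\|+|R\phi|_{1/2}\le C_\delta\|\phi\| .
$$

Define

$$
\widetilde W=\chi W+\mathcal K\chi W,\qquad\mathcal K=\operatorname{Op}(\sigma)\Lambda R .
$$

We have $\|\mathcal K\|\le2C\delta$. Fix $\delta$ so that this is at most $\frac12$, and only then choose the support of $\chi$. We obtain $\|\chi W\|\le2\|\widetilde W\|$.

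We check the hypotheses of Lemma 2.5. For a smooth coefficient $A$ we have $[R,A]=RO_0R$, and hence

$$
[\mathcal K,A]=O_0R+O_1RO_0R .
$$

Thus $[\mathcal K,A]\partial_j$, $\partial_j[\mathcal K,A]$, $\Lambda[\mathcal K,A]$ and $[\mathcal K,\partial_j]$ are bounded on $L^2$ for $j=0,1,2,3$. As $\mathcal K$ is scalar, $\widetilde W$ solves (2.4a–f) with sources of the size required in the lemma.

To find its trace, put $Y_*=\operatorname{Op}\big(\Lambda(G-\lambda_*\Lambda)^{-1}\big)\chi Y$. By (2.16), $(\partial_1-\lambda_*\Lambda)Y_*\simeq\Lambda\chi Y$. Therefore $\Lambda R\chi Y=Y_*+R\phi$ for a remainder $\phi$, and the trace of $R\phi$ is regular by (2.14). On the boundary,

$$
\widetilde Y=\operatorname{Op}\big(I+\sigma\Lambda(G-\lambda_*\Lambda)^{-1}\big)\chi Y+\text{a regular function}.
$$

So $|\widetilde Y|\lesssim\mathcal R$ by (2.17), and $\widetilde\pi$ is regular by the property of (2.24). Lemma 2.5 now gives $\|\chi W\|\lesssim\gamma^{-1/2}\mathcal R$ on the glancing side.

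Next apply the second estimate in (2.22) to $\chi W$ itself. It bounds $|\partial_0^{-1}\operatorname{Op}(\ell_g)\chi Y|_{1/2}$ by $C\gamma^{-1/2}\mathcal R$. The five regular forms obey the same bound by (2.14). Hence $|\partial_0^{-1}\chi Y^\pm|_{1/2}\lesssim\gamma^{-1/2}\mathcal R$ on both sides.

Finally, (2.21) bounds $\chi W$ on the elliptic side. This proves (2.20) and completes the proof of Proposition 2.4. ∎

### 2.4 High-Order Estimates

Consider the following problem for $Y$. Define $\boldsymbol\xi=\partial_0^{-1}\mathbf z$ and $\mathbf h$ by (2.3), and impose (2.4) with the sources (2.5). We also allow a prescribed source $F_6=f_6$, which we include in $f$. For $\varepsilon=0$ and $f_6=0$ this is (2.1).

Let $\mathrm D^\alpha$ denote a product of $|\alpha|$ factors chosen from the number $\gamma$ and the true derivatives in $t,y_2,y_3$. Put

$$
\begin{aligned}
\mathcal A_m&=\sum_{|\alpha|=m}\big(\|\mathrm D^\alpha W\|_\sharp+|\partial_0^{-1}\mathrm D^\alpha Y|_{1/2}\big),\\
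\mathcal B_m&=\sum_{|\alpha|=m}\big(\|\Lambda\mathrm D^\alpha f\|+|\Lambda\mathrm D^\alpha\tilde g|\big),\\
\mathcal M_m&=1+\|(u-\bar u,\varpi-\bar\varpi)\|_{H^{m+N}} .
\end{aligned}
$$

**Lemma 2.6.** *For each $m$ there is $\gamma_m$ such that, for $\gamma\ge\gamma_m$ and uniformly in $\varepsilon$,*

$$
\mathcal A_m\le C_m(\mathcal B_m+\mathcal M_m\mathcal B_0). \tag{2.25}
$$

*Proof.* The terms $\mathcal C(W,\boldsymbol\xi)$ and $\mathcal C(\boldsymbol\xi^+,\boldsymbol\xi^-)$ contribute at most $C\mathcal A_0$ to $\mathcal N$. They are absorbed in (2.15), which proves the case $m=0$.

For $m>0$ apply (2.15) to $\mathrm D^\alpha W$. The equations (2.4d,e) have constant coefficients in $\mathbf h$, so no derivative of $\mathbf h$ is multiplied by a variable coefficient. The only normal derivatives in the commutators are thus those of $Y$, and we eliminate them using the equation for $\partial_1Y$.

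Each resulting interior term is an operator of order zero, with norm at most $C_m\mathcal M_j$, applied to $\mathrm D^{\alpha'}W$ with $|\alpha'|\le m-j$, or to the corresponding derivative of the data. In (2.4f) and (2.4g) the commutators contain one derivative fewer. This pays for the factor $\Lambda$ in $\|\Lambda F_6\|$. It also pays for the factor $\partial_0$ in $Y=\partial_0\partial_0^{-1}Y$ on the boundary. We obtain

$$
\gamma\mathcal A_m\le C_m\sum_{j=0}^m\mathcal M_j(\mathcal A_{m-j}+\mathcal B_{m-j}).
$$

All the norms involved are equivalent to Hilbert norms that are invariant under tangential translations. So $\mathcal A_j$, $\mathcal B_j$ and $\mathcal M_j$ satisfy the usual interpolation inequalities. Since $\mathcal M_0\le2$, the right side is at most $C_m\big(\mathcal A_m+\mathcal B_m+\mathcal M_m(\mathcal A_0+\mathcal B_0)\big)$. Take $\gamma$ large and use the case $m=0$. ∎

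### 2.5 Proof of Theorem 2.1

Fix $m\ge3$, $\gamma\ge\gamma_m$ and $\varepsilon>0$. The multipliers $\partial_0^{\pm1},\partial_2,\partial_3$ are then bounded. The problem of §2.4 defines a bounded operator

$$
H^1(\mathbb R_\pm;H^m(\mathbb R^3))\ni Y\longmapsto(f,\tilde g)\in L^2(\mathbb R_\pm;H^m(\mathbb R^3))\times H^m(\mathbb R^3).
$$

Along the segment from $(\bar u,\bar\varpi)$ to $(u,\varpi)$ this operator is norm continuous. It is uniformly bounded below on that segment, by (2.25), density, and the equation for $\partial_1Y$.

At the planar state the problem is equivalent, after a Fourier transform, to the ordinary differential equation $\partial_1Y=GY+\text{source}$ with $[Y]$ prescribed. The frequencies $(\tau,\eta)$ range over a compact subset of $\{\operatorname{Re}\tau>0\}$, so the operator is invertible by Lemma 2.3(a). By the method of continuity it is invertible at $(u,\varpi)$.

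Take $f_6=0$ and let $\varepsilon\to0$. The estimate (2.25) is uniform, and the equation bounds $\partial_1Y$ in $L^2(\mathbb R_\pm;H^{m-1})$. A weak limit solves the problem with $\varepsilon=0$ and satisfies (2.25).

We next recover the normal derivatives. By (2.3), $\mathbf h$ contains the single normal derivative $\partial_1\boldsymbol\xi$, and $\boldsymbol\xi=\partial_0^{-1}\mathbf z$. The equation for $Y$ thus has the form

$$
\partial_1Y-\mathcal C\,\partial_0^{-1}\big(\varpi M^{-1}\partial_1z\big)=\text{terms with at most one tangential derivative of $Y$, and data}.
$$

Since $\|\partial_0^{-1}\|\le\gamma^{-1}$, the left side can be solved for $\partial_1Y$. Differentiate repeatedly in $y_1$ and interpolate the commutators as in Lemma 2.6. After increasing $\gamma_m$, this bounds the full $H^m$ norm of $Y$ by

$$
C(m,\gamma)\big(\|(f,\tilde g)\|_{H^{m+1}}+\mathcal M_m\|(f,\tilde g)\|_{H^1}\big).
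$$

The same bound follows for $\boldsymbol\xi$, and hence for $\delta u$.

It remains to compare different values of $\gamma$ and to prove the support properties. Let $\mathsf w(t,y)$ be a positive weight. Suppose that $\nabla_{t,y}\log\mathsf w$ has $C^N$ norm at most $\kappa_0\gamma$, where $\kappa_0$ is a small constant. Then $\mathsf wW$ solves (2.4) with additional interior sources of $\sharp$ norm $O(\kappa_0\gamma\|\mathsf wW\|_\sharp)$. The identity

$$
\partial_0(\mathsf w\boldsymbol\xi)=\mathsf w\mathbf z+(\partial_t\log\mathsf w)\,\mathsf w\boldsymbol\xi
$$

shows that $\mathsf w\boldsymbol\xi$ is still controlled by $\partial_0^{-1}(\mathsf wz)$. All these terms are absorbed in (2.15). So if $\mathsf wW\in H^2$,

$$
\gamma\|\mathsf wW\|\lesssim\|\Lambda(\mathsf wf)\|+|\Lambda(\mathsf w\tilde g)|. \tag{2.26}
$$

We now argue as in [2, Chapter 7]. For $\gamma\le\gamma'\le\gamma+1$, use (2.26) with $\mathsf w=(1+e^{(\gamma'-\gamma)t})^{-1}$ on the difference of the solutions built with $\gamma$ and $\gamma'$. This shows that they agree once the exponential factors are removed. So there is a single solution, valid for all $m$ and all $\gamma\ge\gamma_m$.

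Take $\mathsf w=1$ and let $\gamma\to\infty$. The solution then vanishes for $t<t_0$ whenever the data do. This gives the initial condition. It also gives uniqueness for $t<1$, by extending a solution of the homogeneous problem arbitrarily beyond $t=1$.

Taking $\mathsf w=e^{-\gamma\kappa\langle y\rangle}$ with $\kappa$ small and letting $\gamma\to\infty$ proves the last assertion of the theorem. Finally, (2.2) is the $H^m$ bound above with $\gamma=\gamma_m$. ∎

## 3 Proof of Theorems 1.1 and 1.2

### 3.1 Nash–Moser Inversion

**Proposition 3.1.** *There are integers $m_0,m_1$ and a number $\delta_1>0$ with the following property. Let $m\ge m_0$ and*

$$
\mathbf d=(\varpi-\bar\varpi,\ u^a-\bar u,\ f,\ g)\in H^{m+m_1},\qquad\|\mathbf d\|_{H^{m_0+m_1}}<\delta_1,
$$

*where $f$ and $g$ vanish for $t<0$. Then there is $V\in H^m(\varOmega^\pm)$, vanishing for $t<0$, such that*

$$
\mathbb L(u^a+V)-\mathbb L(u^a)=f,\qquad\mathbb B(u^a+V)-\mathbb B(u^a)=g, \tag{3.1}
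$$

*and $\|V\|_{H^m}\le C_m\|\mathbf d\|_{H^{m+m_1}}$. If $\mathbf d\in H^\infty$, then $V\in H^\infty$.*

*Proof.* We use Hamilton's form of the Nash–Moser theorem [6, Theorems II.3.1.1 and III.1.1.1]. Suppose that a smooth tame map between tame Fréchet spaces has an invertible derivative at every point of an open set, and that the family of inverses is continuous and tame. Then the map is locally invertible, and its local inverses are smooth and tame.

The space $H^\infty(\mathbb R^n)$ is tame, by the Littlewood–Paley decomposition. Seeley's extension operator $\mathsf E$ shows that the spaces $H^\infty$ on $\varOmega^\pm$ and $\varSigma$ are tame direct summands of such spaces. The same holds for the subspaces of functions vanishing for $t<0$, by the projection $\phi\mapsto\phi-\mathsf E(\phi|_{t<0})$.

Consider the map $(\varpi-\bar\varpi,u^a-\bar u,V)\mapsto\mathbf d$ defined by (3.1). It is smooth and tame near zero, by the Moser inequalities. Its derivative is triangular. The only nontrivial diagonal block is problem (2.1) at the basic state $u^a+V$. By Theorem 2.1 the derivative has a tame family of inverses. That family is continuous by the resolvent identity and (2.2).

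Let $\Phi$ be the local inverse, with $\Phi(0)=0$. Its derivative is tame and linear in the increment. So on a ball in some $H^{m_0+m_1}$,

$$
\|\Phi'(\mathbf d)\mathbf d'\|_{H^m}\le C_m\big(\|\mathbf d'\|_{H^{m+m_1}}+\|\mathbf d\|_{H^{m+m_1}}\|\mathbf d'\|_{H^{m_0+m_1}}\big).
$$

Integration along segments gives the stated bound. It also gives Lipschitz continuity from bounded sets of $H^{m+m_1}$ to $H^m$. Hence $\Phi$ extends by density to data of finite regularity. ∎

### 3.2 Proof of Existence near the Front

Take data as in Theorem 1.1 and a point of $\Gamma_0$. After a Euclidean and a Galilean transformation, this point is the origin, $n=e_1$ there, and $Z_0(0)=0$. Let $\bar u$ be the planar discontinuity determined by $U_0^\pm(0)$. It is stable by hypothesis.

Construct $X_0$ and $\varpi$ near the origin as in Section 1. The equation $\mathbb L(u)=0$ determines the Taylor series of $u$ in $t$. By Borel's lemma, choose a smooth $u^\circ$ on each side with this series. Then $\mathbb L(u^\circ)$ vanishes to infinite order at $t=0$. By compatibility, so does $\mathbb B(u^\circ)$.

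Problem (1.10) is invariant under the scaling

$$
u_\varsigma(t,y)=(\varsigma^{-1}X,\log\rho,S)(\varsigma t,\varsigma y),\qquad\varpi_\varsigma(y')=\varpi(\varsigma y'). \tag{3.2}
$$

As $\varsigma\to0$, we have $u^\circ_\varsigma\to\bar u$ and $\varpi_\varsigma\to\bar\varpi$ in $C^\infty$ on compact sets. Choose compactly supported cutoffs $\psi,\psi_1$, equal to one near the origin, with $\psi=1$ near $\operatorname{supp}\psi_1$. Set

$$
u^a=\bar u+\psi(u^\circ_\varsigma-\bar u),\qquad(f,g)=-\mathbf 1_{t>0}\,\psi_1\big(\mathbb L(u^a),\mathbb B(u^a)\big).
$$

Cut off $\varpi_\varsigma-\bar\varpi$ in the same way, outside the projection of $\operatorname{supp}\psi$. The resulting $\mathbf d$ is smooth and tends to zero in $H^\infty$.

For small $\varsigma$, Proposition 3.1 gives $V$. Then $u^a+V$ solves (1.10) for $t\ge0$ on the set where $\psi_1=1$, and it has the prescribed initial data. Near the origin, $X^\pm(t,\cdot)$ are diffeomorphisms that map the two half-spaces to opposite sides of a common smooth surface. Undoing (3.2) and (1.9) gives a local solution of (1.1), (1.3).

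### 3.3 Proof of Uniqueness

Let two smooth solutions have the same data near a point of $\Gamma_0$. Write them as $u_1,u_2$ in the coordinates (1.9), with the same $X_0$ and $\varpi$. They have the same Taylor series at $t=0$.

Rescale by (3.2). Let $\delta u=u_{2,\varsigma}-u_{1,\varsigma}$ for $t\ge0$ and $\delta u=0$ for $t<0$. This function is smooth on each side in the set

$$
\mathcal V=\{t+\kappa\langle y\rangle\le2\kappa\}.
$$

Extend $u_1$ smoothly to $t<0$ before rescaling. Cut off $u_{1,\varsigma}-\bar u$ and $\varpi_\varsigma-\bar\varpi$ outside a neighborhood of $\mathcal V\cap\{t\ge0\}$. For small $\varsigma$, Theorem 2.1 applies to the resulting basic state.

By Taylor's formula, $\delta u$ solves (2.1) in $\mathcal V$ with sources $(f,g)$ quadratic in $\delta u$. They involve at most two derivatives of $\delta u$ in the interior and one on the boundary. Extend these sources across $\partial\mathcal V$ by Seeley reflection in $t$; the extensions still vanish for $t<0$. By the last assertion of Theorem 2.1, the corresponding solution equals $\delta u$ in $\mathcal V$. Thus (2.2) and the trace theorem give

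$$
\|\delta u\|_{H^8(\mathcal V)}\le C\big(\|f\|_{H^{10}(\mathcal V)}+\|g\|_{H^{10}(\mathcal V\cap\varSigma)}\big)\le C\|\delta u\|_{C^{12}(\mathcal V)}\|\delta u\|_{H^8(\mathcal V)} .
$$

In the last step we used that, in each product, the factor with fewer derivatives has at most seven. The constant $C$ is independent of $\varsigma$, and $\|\delta u\|_{C^{12}(\mathcal V)}\to0$ as $\varsigma\to0$. Hence $\delta u=0$ in $\mathcal V$ for small $\varsigma$. The two solutions and their fronts therefore agree near the given point.

### 3.4 End of the Proofs

*Proof of Theorem 1.1.* Near points off $\Gamma_0$, local existence and uniqueness are classical, since (1.1) is symmetrizable hyperbolic [10]. Near points of $\Gamma_0$ they were proved in §§3.2–3.3.

Choose a locally finite cover of $\mathbb R^3$ by balls, with a local solution defined for a short time near the closure of each ball. By local uniqueness and compactness, any two of these solutions agree on their overlap for a short time. They therefore define a solution in a neighborhood of $\{t=0\}$. Local uniqueness also gives the uniqueness assertion.

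If the data are planar outside a compact set, use the planar solution there. Finitely many balls then suffice, and the neighborhood contains a strip. ∎

*Proof of Theorem 1.2.* By scaling we may assume $T=1$. For small $d_0$, the map $X_0$ is globally defined. The difference $X_0-\bar X$ has compact support in $y'$, is independent of $y_1$ for large $|y_1|$, and is $O(d_0)$ in $C^{m-2}$. The initial time derivatives of $u$ given by the equations have compact support and are $O(d_0)$ in the corresponding Sobolev spaces.

Let $L'$ be large, and cut off $X_0-\bar X$ outside $|y_1|\le L'+2$. By the trace lifting theorem there is $u^a$ with these initial derivatives up to order $m-4$ and with $\|u^a-\bar u\|_{H^{m-3}}\lesssim d_0$.

Let $\psi_1(y_1)$ equal one for $|y_1|\le L'$ and vanish for $|y_1|\ge L'+1$. Set

$$
(f,g)=-\mathbf 1_{t>0}\big(\psi_1\mathbb L(u^a),\mathbb B(u^a)\big).
$$

By the choice of $u^a$ and by compatibility, these functions lie in $H^{m-7}$ with norm $O(d_0)$.

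Proposition 3.1 now gives a solution of (1.10) for $0\le t\le1$ and $|y_1|\le L'$. Its distance from $\bar u$ in $H^{m-7-m_1}$ is $O(d_0)$. Returning to Eulerian coordinates costs a fixed number of derivatives, and the front is a graph.

Take $L'$ large in terms of $L$ and the characteristic speeds of $\bar U^\pm$. The classical domain of dependence property, used away from the front, shows that the solution equals $\bar U^\pm$ near $x_1=\pm\bar b_1L'/2$ for $0\le t\le1$. We continue it by $\bar U^\pm$ beyond these planes. ∎

## 4 Proof of Theorem 1.3

Rescale so that $a=1$, and put $\varkappa=1/b_1>1$. Condition (1.7) becomes $c^2\varkappa^4\le1/36$; in particular $c\neq a$. For the root in (1.4) set $x=\beta/\omega$. Then

$$
\frac1{\hat r}=1+c^2(1-x^2). \tag{4.1}
$$

### 4.1 Location of the Root

We claim that $x$ lies in the disc $\mathbb D=\{|x-1|\le\varkappa\}$. By continuity it suffices to consider $\operatorname{Re}\tau>0$. There $0<\operatorname{Re}\beta=b_1\operatorname{Re}k_1<\operatorname{Re}\omega$.

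At $\eta=0$ we have $x=b_1/c_f\in(0,1)$. By connectedness, it is enough to show that $x\in\mathbb D$ implies $|x-1|<\varkappa$.

If $x\in\mathbb D$, then $|x|\le2\varkappa$, and

$$
\operatorname{Re}(x^2\bar\omega)=\big(4(\operatorname{Re}x)^2-|x|^2\big)\operatorname{Re}\omega-2\operatorname{Re}x\operatorname{Re}\beta\le16\varkappa^2\operatorname{Re}\omega .
$$

By (4.1), $\operatorname{Re}(\bar\omega/\hat r)>0$, that is, $\operatorname{Re}(\hat r\omega)>0$. Therefore

$$
0<\operatorname{Re}(\bar\omega\,k\cdot k)=2\operatorname{Re}k_1\operatorname{Re}(k_1\bar\omega)-|k|^2\operatorname{Re}\omega .
$$

Since $\operatorname{Re}k_1<\varkappa\operatorname{Re}\omega$, this gives $|k|^2<2\varkappa\operatorname{Re}(k_1\bar\omega)$. Equivalently, $|k/\omega-\varkappa e_1|<\varkappa$. Taking the product with the unit vector $b$ proves the claim.

On $\mathbb D$ we have $c^2|1-x^2|\le3c^2\varkappa^2\le\frac1{12}$. Hence $|\hat r|\le\frac{12}{11}$, $|\hat r-1|\le\frac1{11}$ and $\operatorname{Re}\hat r^{-1}\ge\frac{11}{12}$. It follows that

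$$
\mathcal Q(\hat Y)\ge|\hat r|^2\big(\operatorname{Re}\hat r^{-1}-\tfrac12(1+c^2)\big)>0 .
$$

For the planar state, $b_\nu=1$ and $\nu=\varkappa e_1$. By (2.10), $\operatorname{Re}\lambda\,\mathcal F(\hat Y)=-\operatorname{Re}\tau\,\mathcal Q(\hat Y)$. Thus

$$
\mathcal F(\hat Y)=\big|\hat z+\tfrac12\varkappa e_1\big|^2-\tfrac14\big(\varkappa^2-1+|\hat r-1|^2\big)\le0, \tag{4.2}
$$

with strict inequality when $\operatorname{Re}\tau>0$. In particular $|\hat z|\le\varkappa$.

### 4.2 Comparison of the Two Sides

Put $\mu=(1-x)/(1+x)=\tau/(\tau+2\beta)$ and $\vartheta=\frac12c^2(1-x)^2\hat r$. By (1.5) and (4.1), the component of $\hat z$ along $b$ is $\vartheta-\frac12$. The bilinear square of its orthogonal component is $\mu(1-c^2\hat r)$. Since $\mu\hat r=\mu-2\vartheta$, we get

$$
\hat z\cdot\hat z=(1-c^2)\mu+\tfrac14+\vartheta^2-(1-2c^2)\vartheta. \tag{4.3}
$$

So $\hat r$ and $\hat z\cdot\hat z$ are rational functions of $x$ with real coefficients, and these functions are the same on both sides. We have

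$$
\frac{d\hat r}{dx}=2c^2x\hat r^2,\qquad\frac{d\vartheta}{dx}=-c^2(1-x)\big(1+c^2(1-x)\big)\hat r^2 .
$$

On $\mathbb D$ this yields

$$
|\vartheta|\le\frac1{66},\qquad\Big|\frac{d\hat r}{dx}\Big|\le\frac{0.14}{\varkappa^3},\qquad\Big|\frac{d}{dx}\big(\vartheta^2-(1-2c^2)\vartheta\big)\Big|\le\frac{0.036}{\varkappa^2}.
$$

For any of these quantities write $\{\phi\}=\phi^+-\overline{\phi^-}$. Both $x^+$ and $\overline{x^-}$ lie in the convex set $\mathbb D$, where $|1+x|\le3\varkappa$. Hence

$$
(1-c^2)|\{\mu\}|\ge\frac{35}{36}\cdot\frac{2|\{x\}|}{9\varkappa^2}\ge\frac{0.216}{\varkappa^2}|\{x\}| .
$$

By (4.3) and $|\hat z^\pm|\le\varkappa$,

$$
2\varkappa|\{\hat z\}|\ge|\{\hat z\cdot\hat z\}|\ge\frac{0.18}{\varkappa^2}|\{x\}|,\qquad\text{so}\qquad\tfrac12|\{\hat r\}|\le\frac{0.07}{\varkappa^3}|\{x\}|\le\tfrac79|\{\hat z\}|. \tag{4.4}
$$

The pressure component of $\{\hat Y\}$ is zero. Polarizing (2.9) therefore gives

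$$
2\varkappa\operatorname{Re}\Delta=\mathcal F(\hat Y^+)+\mathcal F(\hat Y^-)-\big(|\{\hat z\}|^2-\tfrac14|\{\hat r\}|^2\big).
$$

By (4.2) and (4.4), $\operatorname{Re}\Delta<0$ unless $\operatorname{Re}\tau=0$ and $\{\hat z\}=0$. In that case also $\{x\}=0$. We now exclude it.

Suppose first that $\tau\neq0$. The tangential part of $\hat z$ is

$$
\hat z'=-\mu\big(i\eta/\tau+\tfrac12\hat r\,b'\big).
$$

Here $i\eta/\tau$ is real, $\{\mu\}=\{\hat r\}=0$, and $\mu\hat r\neq0$. So $\{\hat z\}=0$ forces $b'^+=b'^-$, contrary to the hypothesis.

Suppose next that $\tau=0$. Then $\hat z'=-i\eta/(2\beta)$, so $\{\hat z\}=0$ forces $\beta^+=-\overline{\beta^-}$. Since $\operatorname{Re}\beta^\pm\ge0$, both numbers are imaginary. By Lemma 2.2(b), $\eta$ is then parallel to both $b'^+$ and $b'^-$, which is again impossible.

Thus $\operatorname{Re}\Delta<0$ on the whole closed half-space, and the jump is stable. ∎
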